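\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\Kl}{\operatorname{Kl}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Counting lattice points at prescribed centres]{Counting lattice points in hyperbolic\\ three-space at prescribed centres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectured square-root cancellation, in mean square over the radius, for the integral points of a Lorentzian quaternary quadric counted around any Diophantine centre. Pointwise, we lower the Lax--Phillips exponent $3/2$ to $4/3$ at these centres and to $7/5$ at all centres. The results apply to the hyperbolic sphere problem for the Picard group.
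\end{abstract}

\maketitle

\section{Introduction}

\subsection{The hyperbolic sphere problem}

Let $\Gamma$ be a lattice in the isometry group of hyperbolic space $\HH^3$, and let $z,w\in\HH^3$. In 1982 Lax and Phillips \cite{LP} showed that
$$
N_\Gamma(X;z,w):=\big|\{\gamma\in\Gamma:\ \cosh d(z,\gamma w)\le X\}\big|
$$
equals a main term of order $X^2$, determined by the small Laplace eigenvalues, up to an error $O(X^{3/2+\eps})$. A single tempered eigenfunction contributes an oscillating term of size $X$, and the error is conjectured to be $O(X^{1+\eps})$. We refer to \cite{PR} for lower bounds and to \cite{CK,CD} for the history. The conjecture has been studied in three forms.

\begin{itemize}
\item For a \emph{random centre}, it was recently proved by Chatzakos and Dimakis \cite{CD}, who treat cocompact lattices and indicate the extension to cofinite ones. Their argument rests on the Borel--Cantelli lemma and, as they stress, gives no information about any prescribed pair of points.

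\item For \emph{prescribed points}, one first seeks any exponent below $3/2$. Cherubini and Katsivelos \cite{CK} record that none has been obtained for any group. In dimension two, Chatzakos, Cherubini, Lester and Risager \cite{CCLR} saved a power of the logarithm over Selberg's corresponding bound, at pairs of Heegner points.

\item For prescribed points and \emph{in mean square over the radius}, the two-dimensional conjecture is a theorem of Chamizo \cite{Ch}. In dimension three the eigenvalues are too numerous for that method. Laaksonen \cite{La} found that it yields only the exponent $4/3$, both here and when counting totally geodesic planes.
\end{itemize}

We solve the third problem, and make progress on the second, for the Picard group with one of the points equal to $j$, and more generally for the arithmetic point sets described next.

\subsection{Integral points on hyperboloids}

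Hyperbolic space is one sheet of a hyperboloid $Q=1$, where $Q$ is a quadratic form of signature $(1,3)$. When $Q$ is integral and $k>0$, the integral solutions of $Q(x)=k$ project to a finite union of orbits of an arithmetic lattice. Elstrodt, Grunewald and Mennicke \cite{EGM} used this to deduce averages of class numbers and representation numbers from the lattice point theorem. When $k<0$, the solutions are the normal vectors of a locally finite family of planes. One can also count the solutions by the circle method, but Weil's bound for Kloosterman sums then leads to the same exponent $3/2$, even for a smooth count (compare \cite{HB}).

\subsection{Main results}
\quad

\textbf{Standing assumptions.} We fix an integer $k\neq0$ and an integer-valued quadratic form $Q(x)=\frac12x^TAx$ on $\Z^4$ of signature $(1,3)$. It may be isotropic or anisotropic over $\Q$. We put $D:=\det A<0$ and $\langle x,y\rangle:=\frac12x^TAy$. We identify $\HH^3$ with a sheet of $\{Q=1\}$, so that $\cosh d(z,w)=\langle z,w\rangle$.
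\medskip

For $z\in\HH^3$ we set
\begin{align*}
N(X,z)&:=\big|\{x\in\Z^4:\ Q(x)=k,\ \ 0<\langle x,z\rangle\le X\}\big|,\\
E(X,z)&:=N(X,z)-\fc X^2 .
\end{align*}
Here $\fc:=4\pi|D|^{-1/2}\mathfrak S$, where $\mathfrak S$ is the singular series \eqref{eq:sing}. We call $z$ \emph{Diophantine} if for every $\eps>0$,
\begin{equation}\label{eq:dio}
\dist(x,\R z)\gg_{z,\eps}|x|^{-1-\eps}\qquad\text{for all }x\in\Z^4\setminus\{0\},
\end{equation}
where the distance and the norm are Euclidean.

This is a mild condition, and it can be verified for individual points. By Roth's theorem, it holds as soon as the ratio of two coordinates of $z$ is an algebraic irrational. By Jarn\'{\i}k's theorem, it fails only on a set of Hausdorff dimension two.

\begin{thm}\label{th:mean}
For every Diophantine $z\in\HH^3$ and every $\eps>0$,
$$
\Big(\frac1X\int_X^{2X}|E(Y,z)|^2\,dY\Big)^{1/2}\ll_{z,\eps}X^{1+\eps}.
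$$
\end{thm}

\begin{cor}\label{cor:point}
Let $z$ be Diophantine and $\eps>0$. Then $|E(X,z)|\le X^{1+\eps}$ for all $X\ge1$ outside a set of finite logarithmic measure, and
$$
E(X,z)\ll_{z,\eps}X^{4/3+\eps}\qquad\text{for all }X\ge1.
$$
\end{cor}

A power saving survives without any hypothesis on the centre.

\begin{thm}\label{th:all}
For every $z\in\HH^3$ and every $\eps>0$,
$$
E(X,z)\ll_{z,\eps}X^{7/5+\eps}.
$$
The implied constant is bounded as $z$ ranges over a compact set.
\end{thm}

\begin{rem}
(1) The pointwise conjecture $E(X,z)\ll X^{1+\eps}$ remains open. Our results concern the full set of solutions of $Q(x)=k$. They count a single orbit when there is one class of solutions, and they say nothing about general lattices.

(2) At rational centres the problem resembles the prime geodesic theorem for the modular group at $x=X^2$. In this analogy $7/5$ corresponds to the exponent $7/10$ of Luo and Sarnak \cite{LS}, and $4/3$ to the exponent $2/3$ that Soundararajan and Young \cite{SY} derive from the Lindel\"of hypothesis. We have not tried to use subconvexity at such centres, as the purpose of Theorem \ref{th:all} is uniformity in $z$.
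\end{rem}

\subsection{Examples}

Let $Q$ be the determinant on the lattice of Hermitian matrices $\left(\begin{smallmatrix}a&b\\ \bar b&d\end{smallmatrix}\right)$ over $\Z[i]$, and let $k=1$. The Picard group $\Gamma=\mathrm{PSL}_2(\Z[i])$ acts by $x\mapsto\gamma x\gamma^*$. A positive definite solution can be reduced so that $a\le d$ and $|b|^2\le a^2/2$. Then $1=ad-|b|^2\ge a^2/2$, which forces $a=d=1$ and $b=0$.

Hence the positive solutions form the orbit of the identity matrix. This is the point $j$ of the upper half-space, and its stabiliser has order $4$. Thus $N_\Gamma(X;z,j)=4N(X,z)$. Reading off the leading constant from \cite{LP}, we obtain for \emph{every} $z$
$$
N_\Gamma(X;z,j)=\frac{2\pi X^2}{\operatorname{vol}(\Gamma\backslash\HH^3)}+O(X^{7/5+\eps}).
$$
Suppose that $z=u+vi+tj$, and that one of $u$, $v$, $u^2+v^2+t^2$ is an algebraic irrational, as for $z=\sqrt2+j$. Then the error is $O(X^{4/3+\eps})$ pointwise and $O(X^{1+\eps})$ in mean square. Since $N_\Gamma$ is symmetric, these statements also count the orbit of $z$ in balls around $j$. The same reduction applies to the Bianchi groups of $\Q(\sqrt{-3})$ and $\Q(\sqrt{-7})$.

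For $k<0$ and any $Q$, the distance from $z$ to the plane $x^\perp$ has hyperbolic sine $|\langle x,z\rangle|/\sqrt{|k|}$. In this case Theorem \ref{th:mean} gives the conjectured mean square in the plane counting problem of \cite{La}, for the family of all planes with $Q(x)=k$.

\subsection{Method of proof}

Rudnick and Sarnak \cite{RS} observed that sums of eigenfunctions over point sets like ours detect only theta lifts from $\mathrm{SL}_2$, which form a thin part of the spectrum. This is the underlying reason for our gain, although we never use the spectral theory of $\HH^3$.

We apply the delta method \cite{DFI1,HB} and then the Kuznetsov formula with the spectral large sieve, in the manner of Deshouillers and Iwaniec \cite{DI1,DI2}. The sharp cutoff involves only the linear form $\langle x,z\rangle$. Consequently the dual variables lie in a tube of essentially bounded radius, as they do in the small cap problem of \cite{Sa,BKS}. The dual quadratic form is almost injective on this tube, so the large sieve gives square-root cancellation along it. Only lattice points very close to the axis of the tube can cause a loss, and \eqref{eq:dio} makes them sparse enough. Since $D<0$, all the automorphic forms that occur have odd weight, and no exceptional eigenvalues intervene.

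Section \ref{sec:kl} proves a mean value theorem for sums of Kloosterman sums, with no reference to the counting problem. Section \ref{sec:proof} applies it.

\section{Sums of Kloosterman sums with a variable twist}\label{sec:kl}

Write $e(x)=e^{2\pi ix}$. In this section we fix $k\ne0$, coprime integers $r,s\ge1$, a real character $\chi_1$ modulo $s$, and a character $\psi$ modulo $r$, such that
\begin{equation}\label{eq:odd}
\chi_1(-1)\psi(-1)=-1.
\end{equation}
Implied constants may depend on these data and on $\eps$. For $\ell\in\Z$ and $c\ge 1$ we define
\begin{equation}\label{eq:Kl}
\Kl(\ell;c):=\psi(c)\sum_{\substack{a,d\bmod c\\ adr\equiv1\,(c)}}\chi_1(a)\,e\Big(\frac{ka+\ell d}{c}\Big)
\end{equation}
if $s\mid c$ and $(c,r)=1$, and $\Kl(\ell;c):=0$ otherwise. Changing the signs of both $k$ and $\ell$ multiplies this by $\chi_1(-1)$, so we may assume in this section that $k>0$.

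These are Kloosterman sums for $\Gamma_0(rs)$ with the odd character $\chi=\chi_1\bar\psi$, by the following standard computation (compare \cite{KY}). Choose integers $u,v$ with $ru-sv=1$, and let
$$
\sigma=\begin{pmatrix}u\sqrt r&v/\sqrt r\\ s\sqrt r&\sqrt r\end{pmatrix}.
$$
This Atkin--Lehner element is a scaling matrix for the cusp $\fb=\sigma\infty$. The cusp is singular for $\chi$, because the lower right entry of $\sigma\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\sigma^{-1}$ is $1+urs$. The coset $\Gamma_0(rs)\sigma$ consists of the matrices
$$
M=\begin{pmatrix}a\sqrt r&b/\sqrt r\\ c\sqrt r&d\sqrt r\end{pmatrix},\qquad a,b,c,d\in\Z,\quad adr-bc=1,\quad s\mid c,
$$
and the lower right entry of $M\sigma^{-1}$ is $dru-cv$. Therefore, in the notation of \cite[\S4.1]{Dr},
\begin{equation}\label{eq:cusp}
S_{\infty\fb}(k,\ell;c\sqrt r)=\chi_1(r)\psi(-v)\Kl(\ell;c).
\end{equation}

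We next recall the spectral tools. Let $\int\cdots d\varpi$ denote the sum over an orthonormal basis of Maass cusp forms of weight one and character $\chi$, together with the usual integral over Eisenstein series. The Laplacian in weight one is bounded below by $1/4$ (see \cite[\S4]{DFI2}), so \emph{all spectral parameters $t=t_\varpi$ are real}. For $n\ge1$, let $\rho_{\varpi\fa}(\pm n)$ be the coefficient of $W_{\pm1/2,it}(4\pi ny)e(\pm nx)$ in the Fourier expansion at the cusp $\fa$, and put
$$
\nu_{\varpi\fa}(\pm n):=\Big(\frac{n(1+|t|)^{\pm1}}{\cosh\pi t}\Big)^{1/2}\rho_{\varpi\fa}(\pm n).
$$
Let $\mathcal B_w$ be an orthonormal basis of holomorphic cusp forms of odd weight $w\ge3$. For $f\in\mathcal B_w$ with Fourier coefficients $\rho_{f\fa}(n)(4\pi n)^{w/2}$, put $\nu_{f\fa}(n):=(\Gamma(w)n)^{1/2}\rho_{f\fa}(n)$.

The \emph{Kuznetsov formula} \cite[Lemma 4.5]{Dr} states that for $\phi\in C_c^\infty(0,\infty)$,
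\begin{equation}\label{eq:kuz}
\sum_{c}\frac{S_{\infty\fb}(k,\pm n;c)}{c}\,\phi\Big(\frac{4\pi\sqrt{kn}}{c}\Big)
=\int\phi^\pm(t)\,\overline{\nu_{\varpi\infty}(k)}\,\nu_{\varpi\fb}(\pm n)\,d\varpi+\mathcal H^\pm .
\end{equation}
Here $c$ runs over the moduli of the pair of cusps, $\mathcal H^-=0$, and
\begin{align*}
\phi^+(t)&=\frac{2\pi i\,t}{(1+|t|)\sinh\pi t}\int_0^\infty\big(J_{2it}(x)+J_{-2it}(x)\big)\phi(x)\frac{dx}x,\\
\phi^-(t)&=-8i\cosh(\pi t)\int_0^\infty K_{2it}(x)\phi(x)\frac{dx}x,\\
\mathcal H^+&=\sum_{w}4i^w\Big(\int_0^\infty J_{w-1}(x)\phi(x)\frac{dx}x\Big)\sum_{f\in\mathcal B_w}\overline{\nu_{f\infty}(k)}\,\nu_{f\fb}(n).
\end{align*}
The \emph{spectral large sieve} \cite[Proposition 4.7]{Dr} states that for a singular cusp $\fa$, $S\ge1$ and $L\ge1/2$, each of the quantities
\begin{equation}\label{eq:ls}
\int_{|t|\le S}\Big|\sum_{L<n\le2L}\alpha_n\nu_{\varpi\fa}(\pm n)\Big|^2d\varpi,
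\qquad
\sum_{w\le S}\sum_{f\in\mathcal B_w}\Big|\sum_{L<n\le2L}\alpha_n\nu_{f\fa}(n)\Big|^2
\end{equation}
is $\ll(S^2+L^{1+\eps})\sum|\alpha_n|^2$.

For the fixed index $k$ we need a bound in windows of unit length.

\begin{lem}\label{l:window}
For $\tau\ge0$,
$$
\int_{||t|-\tau|\le1}|\nu_{\varpi\infty}(k)|^2\,d\varpi\ll1+\tau .
$$
\end{lem}

\begin{proof}
By \eqref{eq:ls} we may assume that $\tau$ is large. Fix a nonzero smooth function $\beta\ge0$ supported in $[2,3]$. Let $\mathcal P$ be the Poincar\'e series of weight one and character $\chi$ formed from $\beta(y)y^{1/2+i\tau}e(kx)$. Distinct translates of the region $\{y>1\}$ are disjoint, so $\|\mathcal P\|_2\ll1$. By unfolding, the inner product of $\varpi$ with $\mathcal P$ is
\begin{equation}\label{eq:unfold}
\rho_{\varpi\infty}(k)\int_0^\infty W_{1/2,it}(4\pi ky)\,\beta(y)\,y^{-3/2-i\tau}\,dy .
\end{equation}
For $x$ in a compact subset of $(0,\infty)$ and large $|t|$, the hypergeometric series for the Whittaker function gives
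$$
W_{1/2,it}(x)=\sum_\pm\frac{\Gamma(\mp2it)}{\Gamma(\mp it)}\,x^{1/2\pm it}\big(1+O(|t|^{-1})\big),
\qquad
\Big|\frac{\Gamma(2it)}{\Gamma(it)}\Big|^2=\frac1{4\cosh\pi t}.
$$
If $||t|-\tau|\le1$, then $|\int\beta(y)y^{i(|t|-\tau)}dy/y|\gg1$, while $\int\beta(y)y^{-i(|t|+\tau)}dy/y\ll\tau^{-1}$. So \eqref{eq:unfold} has modulus $\gg|\rho_{\varpi\infty}(k)|(\cosh\pi t)^{-1/2}$, and Bessel's inequality finishes the proof.
\end{proof}

Fix $W\in C_c^\infty(0,\infty)$ with $W=1$ on $[1/20,20]$. Let $C\ge2$ and $1/2\le L\ll C^2$, and put $x_0:=\sqrt L/C$. We define
$$
Z(\ell,\tau):=\sum_{c\ge1}\frac{\Kl(\ell;c)}{c}\,W\Big(\frac{\sqrt{|\ell|}}{c\,x_0}\Big)\Big(\frac{\sqrt{|\ell|}}{c}\Big)^{i\tau}.
$$

\begin{lem}\label{l:mv}
Let $(\alpha_\ell)$ be supported on integers of one sign with $L<|\ell|\le2L$. Then for $S\ge1$,
$$
\int_{-S}^S\Big|\sum_\ell\alpha_\ell Z(\ell,\tau)\Big|^2d\tau\ll C^\eps(S^2+L)\sum_\ell|\alpha_\ell|^2 .
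$$
\end{lem}

\begin{proof}
We use \eqref{eq:cusp} and apply \eqref{eq:kuz} with $\phi(x)=W(x/x_1)x^{i\tau}$, where $x_1=4\pi x_0\sqrt{k/r}$. Note that $C^{-1}\ll x_1\ll1$. We claim that
\begin{equation}\label{eq:transform}
\phi^\pm(t)\ll(\log C)(1+|t|)^{-1/2}\Delta(t,\tau),\qquad
\Delta(t,\tau):=\big(1+\big|2|t|-|\tau|\big|\big)^{-10}.
\end{equation}

For $|t|\ge1$, we write $K_{2it}=\pi(I_{-2it}-I_{2it})/(2\sin 2\pi it)$ and expand $J_{\pm2it}$ and $I_{\pm2it}$ in power series. Up to sign, the $j$th term is $(x/2)^{2j\pm2it}/(j!\,\Gamma(j+1\pm2it))$, and
$$
|\Gamma(j+1+2it)|\ge|\Gamma(1+2it)|\gg|t|^{1/2}e^{-\pi|t|}.
$$
Integration by parts gives
$$
\int_0^\infty W(x/x_1)\,x^{2j+i(\tau\pm2t)}\frac{dx}x\ll B^j\Delta(t,\tau)
$$
for some constant $B$. Summing over $j$ proves \eqref{eq:transform} in this range. For $|t|\le1$ and $x\asymp x_1$, the functions $(x\partial_x)^jJ_{2it}(x)$ and $(x\partial_x)^jK_{2it}(x)$ are $O_j(\log C)$, and we integrate by parts directly.

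In the same way, $\int J_{w-1}(x)\phi(x)\,dx/x\ll w^{-10}(1+|\tau|)^{-2}$. By the Cauchy--Schwarz inequality and \eqref{eq:ls}, the holomorphic terms contribute $O(C^\eps L\sum|\alpha_\ell|^2)$ to the integral in the statement.

Put $A_\varpi=\sum_\ell\alpha_\ell\nu_{\varpi\fb}(\ell)$. By \eqref{eq:transform} and Lemma \ref{l:window}, the square of the remaining part is
$$
\ll C^\eps\int\Delta(t,\tau)\frac{|\nu_{\varpi\infty}(k)|^2}{1+|t|}\,d\varpi\cdot\int\Delta(t,\tau)|A_\varpi|^2d\varpi
\ll C^\eps\int\Delta(t,\tau)|A_\varpi|^2d\varpi .
$$
Finally, $\int_{-S}^S\Delta(t,\tau)\,d\tau\ll(1+|t|/S)^{-9}$, and we apply \eqref{eq:ls} in dyadic ranges of $t$.
\end{proof}

We now describe the sums that arise in the counting problem. Let $\cM$ be a finite set. To each $m\in\cM$ we attach an integer $\ell_m$, a real number $\lambda_m$, and a smooth function $a_m(y,c)$ supported in $[1/4,4]\times[C/2,2C]$. Given $\Lambda>0$, we put $T:=1+\Lambda/C$ and assume the following.
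\begin{enumerate}
\item[(i)] The $\ell_m$ have a common sign and $L<|\ell_m|\le2L$. Each integer occurs as $\ell_m$ for at most $R$ values of $m$.
\item[(ii)] The $\lambda_m$ have a common sign and $\Lambda<|\lambda_m|\le2\Lambda$. The numbers $\theta_m:=\log(|\lambda_m|/\sqrt{|\ell_m|})$ can be covered by $U$ intervals of length $1/T$.
\item[(iii)] $|(y\partial_y)^i(c\partial_c)^ja_m|\le1$ whenever $i+j\le8$.
\end{enumerate}
Let $F\in C_c^\infty(0,\infty)$ satisfy
\begin{equation}\label{eq:F}
\int_0^\infty F(y)\,y^{i\tau}\frac{dy}y\ll\frac1{1+|\tau|},
\end{equation}
and define
$$
\cS(b):=\sum_{m\in\cM}\sum_{c\ge1}\frac{\Kl(\ell_m;c)}{c}\int_0^\infty F(y/b)\,a_m(y,c)\,e\Big(-\frac{y\lambda_m}{c}\Big)\frac{dy}y .
$$

\begin{thm}[variable twists]\label{th:twist}
Under these assumptions,
$$
\Big(\int_0^\infty|\cS(b)|^2\frac{db}b\Big)^{1/2}+T^{-1/2}\sup_{b>0}|\cS(b)|
\ll C^\eps\big(RU|\cM|\big)^{1/2}\,\frac{T+\sqrt L}{T^{3/2}} .
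$$
The implied constant depends on $F$ only through the constant in \eqref{eq:F}.
\end{thm}

\begin{proof}
Write $\cS(b)=\int F(y/b)\,\Xi(y)\,dy/y$, where $\Xi$ is the sum over $m$ and $c$, and let $\widetilde\Xi(\tau)=\int\Xi(y)y^{-i\tau}dy/y$. By Mellin inversion, Plancherel's theorem and \eqref{eq:F}, the $L^2$ norm and the supremum of $\cS$ are bounded by constant multiples of the $L^2$ norm and the $L^1$ norm, respectively, of $\widetilde\Xi(\tau)/(1+|\tau|)$.

We regard $a_m$ as a function of $v=y|\lambda_m|/c$ and $x=\sqrt{|\ell_m|}/c$. With $V=\Lambda/C$, Mellin inversion and (iii) give
$$
a_m=W(v/V)\,W(x/x_0)\int_{\R^2}\widehat a_m(u)\,v^{iu_1}x^{iu_2}\,du,\qquad\widehat a_m(u)\ll(1+|u|)^{-8}.
$$
Since $y^{-i\tau}=v^{-i\tau}e^{i\tau\theta_m}x^{i\tau}$, it follows that
\begin{equation}\label{eq:Xi}
\widetilde\Xi(\tau)=\int_{\R^2}\omega(\tau-u_1)\sum_{m\in\cM}\widehat a_m(u)\,e^{i\tau\theta_m}Z(\ell_m,\tau+u_2)\,du,
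\end{equation}
where $\omega(\tau)=\int W(v/V)\,e(\mp v)\,v^{-i\tau}dv/v$ and $\pm$ is the sign of the $\lambda_m$.

The second derivative test in the variable $\log v$ shows that $\omega(\tau)\ll T^{-1/2}$. Integration by parts shows that $\omega(\tau)\ll(T+|\tau|)^{-10}$ unless $|\tau|\asymp V$. Hence
\begin{equation}\label{eq:omega}
\frac{|\omega(\tau-u_1)|}{1+|\tau|}\ll(1+|u|)^4\,T^{-3/2}\Big(1+\frac{|\tau+u_2|}{T}\Big)^{-3}.
\end{equation}

Next, for $S\ge T$ and arbitrary complex numbers $\alpha_m$, we claim that
\begin{equation}\label{eq:grouped}
\int_{-S}^S\Big|\sum_m\alpha_me^{i\tau\theta_m}Z(\ell_m,\tau)\Big|^2d\tau
\ll C^\eps RU\,\frac ST\,(S^2+L)\sum_m|\alpha_m|^2 .
\end{equation}
By (ii), we can partition $\cM$ into $O(US/T)$ classes, on each of which $|\theta_m-\theta|\le1/S$ for some $\theta$. On such a class we expand
$$
e^{i\tau\theta_m}=e^{i\tau\theta}\sum_{j\ge0}\frac{(i\tau/S)^j}{j!}\big(S(\theta_m-\theta)\big)^j
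$$
and apply Lemma \ref{l:mv} to each term. Collecting the $m$ with equal $\ell_m$ costs a factor $R$. The Cauchy--Schwarz inequality over the classes then gives \eqref{eq:grouped}.

For fixed $u$ we substitute $\tau\mapsto\tau-u_2$ in the integrand of \eqref{eq:Xi}, and take $\alpha_m=\widehat a_m(u)e^{-iu_2\theta_m}$. We combine \eqref{eq:omega} with \eqref{eq:grouped} for $S=T,2T,4T,\dots$. This shows that the integrand, divided by $1+|\tau|$, has $L^2$ norm
$$
\ll C^\eps(1+|u|)^{-4}\big(RU|\cM|\big)^{1/2}(T+\sqrt L)\,T^{-3/2}.
$$
By the Cauchy--Schwarz inequality in each dyadic range, its $L^1$ norm satisfies the same bound multiplied by $T^{1/2}$. Integrating over $u$ completes the proof.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We begin with the exponential sums attached to the quadric. For $m\in\Z^4$, let $Q^*(m):=\frac12m^TA^{-1}m\in(2D)^{-1}\Z$ and
$$
K(m;c):=\frac1{c^2}\sum_{\substack{a\bmod c\\(a,c)=1}}\ \sum_{x\in(\Z/c\Z)^4}e\Big(\frac{a(Q(x)-k)+m\cdot x}{c}\Big).
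$$
Given $c$, let $r_0$ be the product of the $p^{v_p(8D)}$ over the primes with $v_p(c)<v_p(8D)$. Put
$$
s:=8|D|/r_0,\qquad c_0:=(c,r_0),\qquad r:=r_0c_0^2 .
$$
We call $(r_0,c_0)$ the \emph{type} of $c$. There are finitely many types. The moduli of a given type are exactly the numbers $c=c_0c_1$ with $s\mid c_1$ and $(c_1,r)=1$.

\begin{lem}\label{l:K}
Fix a type and a residue class of $m$ modulo $8D$. Either $K(m;c)$ vanishes for all such $m$ and $c$, or else $\ell_m:=r_0Q^*(m)$ is an integer and $K(m;c_0c_1)$ is a fixed linear combination of sums $\Kl(\ell_m;c_1)$ whose characters satisfy \eqref{eq:odd}. Moreover, uniformly in $m$,
\begin{equation}\label{eq:weil}
K(m;c)\ll c^{1/2+\eps},\qquad\text{and}\qquad K(m;c)\ll1\quad\text{if }Q^*(m)=0 .
\end{equation}
\end{lem}

\begin{proof}
The Chinese remainder theorem gives
$$
K(m;c_0c_1)=K(\bar c_1m;c_0)\,K(\bar c_0m;c_1).
$$
The substitution $x\mapsto-x$ shows that the first factor is an even function of $c_1\in(\Z/c_0\Z)^\times$. It is therefore a fixed combination of even characters of $c_1$.

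Let $e_p$ be the character of $\Q_p/\Z_p$ that agrees with $e$ on $\Z[1/p]$. For $(a,c_1)=1$,
$$
\sum_{x\bmod c_1}e\Big(\frac{aQ(x)+m\cdot x}{c_1}\Big)=c_1^4\prod_{p\mid c_1}\int_{\Z_p^4}e_p\Big(\frac{aQ(x)+m\cdot x}{c_1}\Big)dx .
$$
For $p\mid c_1$ we have $v_p(c_1)\ge v_p(2D)$. So translation by the lattice $c_1A^{-1}\Z_p^4\subset\Z_p^4$ preserves $e_p(aQ(x)/c_1)$, and the integral vanishes unless $A^{-1}m\in\Z_p^4$. This condition is automatic for $p\nmid s$, and for $p\mid s$ it depends only on the class of $m$. Assume that it holds for all $p\mid s$. Then $\ell_m\in\Z$.

We complete the square and use Weil's evaluation of the Gauss integral \cite{We}. The $p$-adic integral equals
$$
e_p\Big(-\frac{Q^*(m)}{ac_1}\Big)\,|c_1|_p^2\,|D|_p^{-1/2}\,\gamma_p\Big(\frac a{c_1}Q\Big),
$$
where $\gamma_p$ is the Weil index. In four variables $\gamma_p(tQ)=(t,D)_p\,\gamma_p(Q)$, where $(\cdot,\cdot)_p$ is the Hilbert symbol, and $\gamma_p(Q)=1$ for $p\nmid2D$. Define real characters modulo $s$ and $r_0$ by
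$$
\chi_1:=\prod_{p\mid s}(\cdot,D)_p,\qquad\chi_2:=\prod_{p\mid r_0}(\cdot,D)_p .
$$
Hilbert reciprocity gives
$$
\prod_{p\mid c_1}(a/c_1,D)_p=\chi_1(a)\chi_2(c_1),\qquad\chi_1(-1)\chi_2(-1)=(-1,D)_\infty=-1 .
$$
Replacing $m$ by $\bar c_0m$ and $a$ by $-a$, we find that $K(\bar c_0m;c_1)$ is a constant multiple of the sum \eqref{eq:Kl} with $\psi=\chi_2$, $\ell=\ell_m$ and modulus $c_1$. Multiplying $\psi$ by an even character preserves \eqref{eq:odd}, so the first assertion follows.

The first bound in \eqref{eq:weil} is now Weil's bound, in the form \cite[Lemma 4.2]{Dr}. If $\ell_m=0$, then \eqref{eq:Kl} is a Gauss sum with fixed frequency $k\neq0$ and a character of fixed conductor, and so it is bounded.
\end{proof}

In particular, the singular series
\begin{equation}\label{eq:sing}
\mathfrak S:=\sum_{c\ge1}c^{-2}K(0;c)
\end{equation}
converges absolutely.

We use the delta method in the following form \cite[Theorem 1, Lemmas 5 and 9]{HB}. There is a smooth function $h(\eta,q)$ on $(0,\infty)\times\R$, vanishing for $\eta>\max(1,2|q|)$, such that for $n\in\Z$ and $X>1$,
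\begin{equation}\label{eq:delta}
\mathbf 1_{n=0}=\frac{\kappa_X}{X^2}\sum_{c\ge1}\ \sum_{\substack{a\bmod c\\(a,c)=1}}e\Big(\frac{an}c\Big)\,h\Big(\frac cX,\frac n{X^2}\Big),\qquad\kappa_X=1+O_B(X^{-B}).
\end{equation}
For $\eta\ll1$, $|q|\le1$ and all $i,j,B\ge0$, it satisfies
\begin{equation}\label{eq:h}
(\eta\partial_\eta)^i(\eta\partial_q)^jh(\eta,q)\ll\eta^{-1}(1+|q|/\eta)^{-B}.
\end{equation}
Also, if $\Omega$ is supported in $[-1,1]$ and has bounded derivatives of every order, then
\begin{equation}\label{eq:approx}
\int\Omega(q)h(\eta,q)\,dq=\Omega(0)+O(\eta).
\end{equation}

\begin{proof}[Proof of Theorems \ref{th:mean} and \ref{th:all}]
Fix a small $\delta>0$. We write $a\preceq b$ for $a\ll_\delta X^{O(\delta)}b$, with an absolute constant in the exponent. Except where \eqref{eq:dio} is used, all constants are locally uniform in $z$.

By a dyadic decomposition, it suffices to prove the stated bounds for
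$$
E^*(b):=E(bX,z)-E(bX/2,z),\qquad1\le b\le2,
$$
with $X$ large. We use the norm of $L^2[1,2]$ for Theorem \ref{th:mean} and the supremum norm for Theorem \ref{th:all}.

\medskip
\noindent\emph{Step 1: Smoothing and Poisson summation.}
Let $X^\delta\le H\le X^{1-\delta}$. Let $F$ be a smooth majorant or minorant of $\mathbf 1_{(1/2,1]}$, supported in $[1/3,4/3]$. We require that $F$ differ from $\mathbf 1_{(1/2,1]}$ only within $1/H$ of the endpoints, and that $F^{(j)}\ll_jH^j$. Then $\int|F'|\ll1$, so \eqref{eq:F} holds uniformly in $H$.

Choose $g\in\mathrm{GL}_4(\R)$, locally bounded in terms of $z$, such that
$$
Q(g(y,y'))=y^2-|y'|^2,\qquad g(1,0)=z\qquad(y\in\R,\ y'\in\R^3).
$$
Then $\langle g(y,y'),z\rangle=y$ and $|\det g|=4|D|^{-1/2}$. For $m\in\Z^4$ write $g^Tm=(\mu_0,\mu')$, so that
\begin{equation}\label{eq:dual}
4Q^*(m)=\mu_0^2-|\mu'|^2 .
\end{equation}

Fix a smooth function $G$ supported in $[-1/100,1/100]$ with $G(0)=1$. We insert the factor $G((Q(x)-k)/X^2)$, detect $Q(x)=k$ by \eqref{eq:delta}, and apply Poisson summation modulo $c$. This gives
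\begin{equation}\label{eq:poisson}
\sum_{Q(x)=k}F\Big(\frac{\langle x,z\rangle}{bX}\Big)=\kappa_X|\det g|\,X^2\sum_{c\le X}\sum_{m\in\Z^4}\frac{K(m;c)}{c^2}\,I(m,c),
\end{equation}
where
$$
I(m,c)=\int_{\R^4}F(y/b)\,G(q)\,h(\eta,q)\,e(-\xi_0y-\xi'\cdot y')\,dy\,dy'.
$$
Here $\eta=c/X$, $(\xi_0,\xi')=(\mu_0,\mu')/\eta$ and $q=y^2-|y'|^2-kX^{-2}$. We may replace $\kappa_X$ by $1$ at negligible cost.

Integration by parts and \eqref{eq:h} show that for every $B$,
\begin{equation}\label{eq:tail}
I(m,c)\ll_B\eta^{-1}\Big(1+|\mu'|+\frac{|\mu_0|}{1+\eta H}\Big)^{-B}.
\end{equation}
Passing to polar coordinates in $y'$, with $\beta=(y^2-q-kX^{-2})^{1/2}$, we also have
\begin{equation}\label{eq:polar}
I(m,c)=\iint F(y/b)\,e(-\xi_0y)\,G(q)\,h(\eta,q)\,\frac{\sin(2\pi|\xi'|\beta)}{|\xi'|}\,dq\,dy .
\end{equation}
By \eqref{eq:h}, $\int|G(q)h(\eta,q)|\,dq\ll1$. So \eqref{eq:polar} is $O(1/|\xi'|)$. One integration by parts in $y$ shows that it is also $O(1/|\xi_0|)$. Thus
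\begin{equation}\label{eq:triv}
I(m,c)\ll\eta/|m|\qquad(m\ne0).
\end{equation}

\medskip
\noindent\emph{Step 2: The main term and the small moduli.}
By \eqref{eq:approx} and \eqref{eq:polar},
$$
I(0,c)=2\pi\int F(y/b)\,y\,dy+O(c/X).
$$
By \eqref{eq:weil}, the terms with $m=0$ therefore contribute
$$
\tfrac34\,\fc\,(bX)^2+O(X^2/H+X\log X)
$$
to \eqref{eq:poisson}.

For $m\ne0$, we insert a smooth partition of unity $\sum_Cw(c/C)=1$. Here $w$ is supported in $[1/2,2]$ and $C\le2X$ runs over powers of two. By \eqref{eq:tail}, for each $C$ we may restrict $m$, at negligible cost, to the tube
\begin{equation}\label{eq:tube}
|\mu'|\le X^\delta,\qquad|\mu_0|\le X^\delta(1+HC/X).
\end{equation}
This tube contains $\preceq1$ lattice points per unit length. Hence $\sum_{m\neq0}|I(m,c)|\preceq c/X$ by \eqref{eq:triv}.

Let $C_0\ge X^\delta$ be a parameter. By \eqref{eq:weil}, the terms with $Q^*(m)=0$ contribute $\preceq X$, and the terms with $C<C_0$ contribute $\preceq XC_0^{1/2}$. Let $\mathcal R(b)$ be the contribution of the remaining terms. Then
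\begin{equation}\label{eq:reduce}
|E^*(b)|\preceq X^2/H+XC_0^{1/2}+\max|\mathcal R(b)|,
\end{equation}
where the maximum is over the majorant and the minorant.

\medskip
\noindent\emph{Step 3: The large moduli.}
Fix $C\ge C_0$. We first isolate the oscillation in \eqref{eq:polar}. If $|\mu'|>C/X$, we write the sine as a sum of two exponentials. Then
$$
e(-\xi_0y)\,\frac{\sin(2\pi|\xi'|\beta)}{|\xi'|}
$$
becomes a sum of two terms $e(-yX\zeta_m/c)\,\Phi_m$, with
$$
\zeta_m=\mu_0\pm|\mu'|,\qquad\Phi_m=\mp\frac{e(\mp|\xi'|(\beta-y))}{2i|\xi'|}.
$$
If $|\mu'|\le C/X$, we keep it as one such term, with
$$
\zeta_m=\mu_0+|\mu'|,\qquad\Phi_m=e(|\xi'|y)\,\frac{\sin(2\pi|\xi'|\beta)}{|\xi'|}.
$$
Let $w_1$ be smooth, supported in $[1/4,4]$ and equal to $1$ on $[1/3,3]$. Put
$$
a_m(y,c)=\frac{X^2}{c}\,w(c/C)\,y\,w_1(y)\int G(q)\,h(c/X,q)\,\Phi_m\,dq .
$$
Up to the factor $|\det g|$, each term contributes
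\begin{equation}\label{eq:shape}
\sum_c\frac{K(m;c)}c\int F(y/b)\,a_m(y,c)\,e\Big(-\frac{yX\zeta_m}c\Big)\frac{dy}y
\end{equation}
to $\mathcal R(b)$.

Since $\beta-y=-(q+kX^{-2})/(\beta+y)$, the function $|\xi'|(\beta-y)$ and its derivatives under $y\partial_y$ and $c\partial_c$ are $O(X^\delta(1+|q|/\eta))$. When $|\mu'|\le C/X$, we have $|\xi'|\le2$, and $\Phi_m$ has bounded derivatives. In both cases \eqref{eq:h} gives
\begin{equation}\label{eq:amp}
(y\partial_y)^i(c\partial_c)^ja_m\preceq\frac{X}{\max(|\mu'|,C/X)}\qquad(i+j\le8).
\end{equation}

We now split the terms into $\preceq1$ blocks. In a block we fix the type of $c$, the class of $m$ modulo $8D$, the kind of term among the three above, and the signs of $\ell_m$ and $\zeta_m$. We also fix dyadic ranges
$$
L<|\ell_m|\le2L,\qquad M<|\zeta_m|\le2M,\qquad P/2<\max(|\mu'|,C/X)\le P .
$$
These parameters are related as follows. If $|\mu_0|\ge2|\mu'|$, then $|m|\asymp|\zeta_m|\asymp|\ell_m|^{1/2}$. Otherwise $|m|\ll X^\delta$. In that case $|\mu_0^2-|\mu'|^2|\gg1$ by \eqref{eq:dual}, so $X^{-\delta}\ll|\zeta_m|\ll X^\delta$. Thus in all cases $|m|$, $M$ and $\sqrt L$ agree up to factors $X^{O(\delta)}$.

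Let $\cM$ be the set of $m$ in a block. By Lemma \ref{l:K} and \eqref{eq:shape}, the block is a bounded combination of sums of the form $\cS(b)$ in the variable $c_1=c/c_0$. The parameter $C$ of Section \ref{sec:kl} is our $C/c_0$, and $\lambda_m=X\zeta_m/c_0$. We check the hypotheses of Theorem \ref{th:twist}.

\begin{itemize}
\item By \eqref{eq:tube}, $C\ge X^\delta$ and $H\le X^{1-\delta}$, we have $L\ll C^2$.

\item We have $T=1+XM/C$. So $\sqrt L\preceq T$, and by \eqref{eq:tube},
\begin{equation}\label{eq:T}
T\preceq H+X/C .
\end{equation}

\item By \eqref{eq:dual} and \eqref{eq:tube}, $\ell_m$ determines $|\mu_0|$ up to $O(X^\delta)$. Hence $R\preceq1$.

\item If $|\mu_0|\ge2|\mu'|$, then $|\zeta_m|/\sqrt{|Q^*(m)|}=2+O(|\mu'|/|\mu_0|)$, and $\theta_m$ lies within $O(P/M)$ of a constant. There are only $\preceq1$ other $m$. Since $XP/C\ge1$, we may take $U\preceq XP/C$.

\item By \eqref{eq:amp}, hypothesis (iii) holds after division by a factor $\preceq X/P$.
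\end{itemize}

Let $\mathcal R_\cM(b)$ be the contribution of the block. Theorem \ref{th:twist} yields
\begin{equation}\label{eq:block}
\|\mathcal R_\cM\|_{L^2[1,2]}+T^{-1/2}\|\mathcal R_\cM\|_{L^\infty[1,2]}
\preceq\frac XP\Big(\frac{XP}{C}\cdot\frac{|\cM|}{T}\Big)^{1/2}
\le X\Big(\frac{|\cM|}{PM}\Big)^{1/2}.
\end{equation}
It remains to count the lattice points in $\cM$.

\medskip
\noindent\emph{Step 4: Arbitrary centres.}
We always have $|\cM|\preceq M$ and $P\ge C/X$. By \eqref{eq:reduce}, \eqref{eq:T} and \eqref{eq:block},
$$
|E^*(b)|\preceq\frac{X^2}H+XC_0^{1/2}+\frac{X^{3/2}H^{1/2}}{C_0^{1/2}}+\frac{X^2}{C_0}.
$$
With $H=X^{3/5}$ and $C_0=X^{4/5}$, the right-hand side is $O(X^{7/5})$. This proves Theorem \ref{th:all}.

\medskip
\noindent\emph{Step 5: Diophantine centres.}
For $m\in\Z^4$, the vector $x=DA^{-1}m$ is integral and $g^{-1}x=\frac D2(\mu_0,-\mu')$. Hence $\dist(x,\R z)\asymp|\mu'|$, and \eqref{eq:dio} gives
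\begin{equation}\label{eq:dualdio}
|\mu'|\gg|m|^{-1-\delta}\qquad(m\ne0).
\end{equation}
We claim that $|\cM|\preceq PM$. If $P$ exceeds a small constant, this follows from $|\cM|\preceq M$.

Otherwise, consider the difference of two distinct points of $\cM\cup\{0\}$. Its component $\mu'$ has length at most $2P$. By \eqref{eq:dualdio} its norm is $\gg P^{-1/(1+\delta)}$, and as $P$ is small, the same holds for its component $|\mu_0|$. Since $P\ge1/X$, the coordinates $\mu_0$ of the points of $\cM\cup\{0\}$ are spaced $\gg X^{-\delta}/P$ apart. They all lie within $\preceq M$ of the origin, which proves the claim.

Now \eqref{eq:block} gives $\|\mathcal R_\cM\|_{L^2[1,2]}\preceq X$ for every block. Taking $H=X^{1-\delta}$ and $C_0=X^\delta$ in \eqref{eq:reduce}, we obtain $\|E^*\|_{L^2[1,2]}\preceq X$. This proves Theorem \ref{th:mean}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
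By Theorem \ref{th:mean} and Chebyshev's inequality, the set of $Y\in[X,2X]$ with $|E(Y,z)|>Y^{1+\eps}$ has logarithmic measure $O(X^{-\eps})$. Summing over dyadic $X$ gives the first assertion.

Let $V=|E(X,z)|$. The function $N(\cdot,z)$ is nondecreasing, and $\fc Y^2$ has derivative $O(X)$ on $[X/2,2X]$. Hence $|E(Y,z)|\ge V/2$ on a subinterval of $[X/2,2X]$ of length $\gg\min(X,V/X)$. This interval lies to the right of $X$ if $E(X,z)>0$, and to the left otherwise. Theorem \ref{th:mean} then gives $V^2\min(X,V/X)\ll X^{3+\eps}$, and so $V\ll X^{4/3+\eps}$.
\end{proof}

\end{document}
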